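\documentclass[12pt]{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{thmletter}{Theorem}
\renewcommand{\thethmletter}{\Alph{thmletter}}
\newtheorem{quesletter}[thmletter]{Question}

\newcommand{\aut}{\operatorname{Aut}}
\newcommand{\out}{\operatorname{Out}}
\newcommand{\sw}{\operatorname{sw}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\p}[1]{\medskip\noindent\textbf{#1.}}

\title{Twisted equations in free groups are undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that no algorithm decides whether an equation with automorphisms has a solution in a free group. This answers a question of Makanin, Problem 10.26(b) of the Kourovka Notebook. The result holds in every rank $n\geq 3$, for single equations, and with only two fixed commuting Nielsen automorphisms. It also holds for closed orientable surface groups of genus at least $2$.

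As an application, we show that the Diophantine problem is undecidable in $\aut(F_n)$ and in $\out(F_n)$ for all $n\geq 4$.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Phi$ be a set of automorphisms of a group $G$. A \emph{$\Phi$-twisted equation} in the variables $X_1,\dots,X_m$ is an expression $w=1$, where $w$ is a word in the symbols
\[
g,\qquad X_r^{\pm1},\qquad \phi(X_r)^{\pm1}\qquad\quad (g\in G,\ \phi\in\Phi,\ 1\leq r\leq m).
\]
A \emph{solution} is an assignment of elements of $G$ to the variables for which $w$ evaluates to the identity. For example, the solutions of $\phi(X)=X$ form the fixed subgroup of $\phi$, and $x\phi(X)=Xy$ has a solution exactly when $x$ and $y$ are twisted conjugate. The basic question is whether the existence of a solution can be decided. For systems of ordinary equations, where $\Phi$ is empty, this is the \emph{Diophantine problem} for $G$.

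Makanin solved the Diophantine problem for free groups \cite{Makanin}. It has since been solved for torsion-free hyperbolic groups \cite{RipsSela}, for right-angled Artin groups \cite{DiekertMuscholl}, and for all hyperbolic groups \cite{DahmaniGuirardel}. In 1986 Makanin asked for two extensions of his theorem \cite[Problem 10.26]{Kourovka}: part (a) asks for an algorithm for twisted conjugacy in a free group, and part (b) asks for an algorithm for arbitrary twisted equations.

Bogopolski, Martino, Maslakova and Ventura answered part (a) positively \cite{BMMV}, using the computability of fixed subgroups \cite{BogopolskiMaslakova}. For part (b), Dahmani and Guirardel gave an algorithm when $\Phi$ generates a finite subgroup of $\out(F_n)$ \cite{DahmaniGuirardel}; see also the work of Diekert and Elder on complexity and solution sets \cite{DiekertElder}. Negative results are known if one allows homomorphisms which are not invertible. Myasnikov, Nikolaev and Ushakov proved that equations $x\phi(X)=\psi(X)y$ with endomorphisms $\phi,\psi$ are undecidable in free groups of large rank \cite{MNU}, and Carvalho recently proved that the Post correspondence problem for free groups is undecidable \cite{Carvalho}. For automorphisms, however, these two problems reduce to twisted conjugacy and to the computation of a fixed subgroup, so both are decidable. To our knowledge, part (b) has remained open.

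We answer it in the negative.

\begin{thmletter}[Corollary \ref{cor:makanin}]\label{intro:makanin}
Let $n\geq3$, and let $a,b,c$ be distinct elements of a basis of $F_n$. Consider the automorphisms
\[
\lambda\colon b\mapsto ab,\qquad \mu\colon b\mapsto bc,
\]
which fix all other basis elements. There is no algorithm which decides whether a given $\{\lambda,\mu\}$-twisted equation has a solution in $F_n$.
\end{thmletter}

Note that $\lambda$ and $\mu$ commute and grow only linearly.

\p{Recursively enumerable sets}
Theorem \ref{intro:makanin} follows from a more precise statement, which also applies to surface groups. For a surface, $\lambda$ and $\mu$ are Dehn twists in two disjoint non-separating curves, and $a$ represents the first curve. Formulas are given in Section \ref{sec:setup}.

\begin{thmletter}[Theorem \ref{thm:re}]\label{intro:re}
Let $G$ be a free group of finite rank at least $3$, or a closed orientable surface group of genus at least $2$. For every recursively enumerable set $D\subseteq\Z$ there is a $\{\lambda,\mu\}$-twisted equation $w(X_0,\dots,X_m)=1$ such that
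\[
D=\{i\in\Z\mid w(a^i,X_1,\dots,X_m)=1\text{ has a solution in }G\}.
\]
\end{thmletter}

Our starting point is the work of Jones and Logan on fixed subgroups of generalised Baumslag--Solitar groups \cite{JonesLogan}. They let an automorphism $\phi$ act on the Bass--Serre tree compatibly with the group, and they follow the error $g^{-1}\phi(g)$ along rays in the minset of $\phi$. For a twist automorphism this error accumulates. In their setting $\phi(g)=gx^l$ leads to $\phi(g^k)=g^kx^{l_k}$, where $l_k$ is a geometric series in the modulus of $g$, and $l_k=kl$ when the modulus is $1$. They use this to construct fixed subgroups which are not finitely generated.

We use the same accumulation to multiply integers. In $F_n$, the twist $\psi=\mu\lambda^i$ and the element $W=b\,\psi(b)\cdots\psi^{k-1}(b)$ satisfy
\begin{equation}\label{eq:intro}
W^{-1}\,b\,\psi(W)=a^{ik}\,b\,c^{k}.
\end{equation}
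Obtaining a product from two letter counts in a repetitive word is an idea which goes back to B\"uchi and Senger \cite{BuchiSenger}, and which Ciobanu and Garreta used for group equations with abelianisation constraints \cite{CiobanuGarreta}. Those papers add counting to the language, whereas here the twists do the counting. As in those papers, the final step is a reduction from Hilbert's tenth problem.

\p{Variable powers of an automorphism}
The obstacle to using \eqref{eq:intro} is that $i$ has to be an unknown, while an equation contains only fixed automorphisms. We therefore need to express the relation $W'=\lambda^i(W)$ by one finite system, for all $i$ and all $W$ at once. The twisted conjugacy class of an element does not change when a power of $\lambda$ is applied to it, so it is enough to recover an element from finitely many twisted conjugacy classes. We prove that this is possible for a large class of HNN extensions. Here $\sim_\phi$ denotes twisted conjugacy, and the remaining terms are defined in Section \ref{sec:hnn}.

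\begin{thmletter}[Theorem \ref{thm:separation}]\label{intro:separation}
Let $G=\langle K,b\mid b^{-1}Cb=C'\rangle$ be an HNN extension in which $C$ and $C'$ have index at least $3$ in $K$, and let $o$ be the base vertex of its Bass--Serre tree. Let $\phi$ be an adapted automorphism of $G$. Suppose that, for some $N\geq1$, the segment $[o,b^No]$ has trivial pointwise stabiliser in $G\rtimes_\phi\Z$. Then there is a finite set $S\subseteq G\times G$ such that, for all $V,W\in G$,
\[
V=W\quad\Longleftrightarrow\quad sVs'\sim_\phi sWs'\ \text{ for all }(s,s')\in S.
\]
\end{thmletter}

The proof uses the compatible action of $\phi$ on the tree. As in \cite[Section 3.1]{JonesLogan}, the relevant minset is an axis, and a conjugating element can be moved along it.

\p{Automorphism groups of free groups}
Twisted equations in $F_{n-1}$ can be rewritten as ordinary equations in the automorphism group of $F_n$. This gives the following application.

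\begin{thmletter}[Theorem \ref{thm:out}]\label{intro:out}
For every $n\geq4$, the Diophantine problem is undecidable in $\aut(F_n)$ and in $\out(F_n)$.
\end{thmletter}

In contrast, $\out(F_2)$ is virtually free, so its Diophantine problem is decidable \cite{DahmaniGuirardel}. Our argument does not cover $\aut(F_2)$, $\aut(F_3)$ or $\out(F_3)$.

The proof of Theorem \ref{intro:makanin} needs two twists which generate a copy of $\Z^2$ in the outer automorphism group. No such pair exists in the two situations below, which we leave open.

\begin{quesletter}
Are twisted equations decidable in $F_2$? Are $\{\phi\}$-twisted equations decidable for each single automorphism $\phi$ of $F_n$?
\end{quesletter}

\section{Preliminaries: twisted equations and compatible actions}

We fix notation for definable sets, twisted conjugacy and HNN extensions, and then record two facts about words. Our reference for group actions on trees is \cite{Serre}. Automorphisms are composed from right to left, and $[x,y]=x^{-1}y^{-1}xy$.

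\subsection{Diophantine sets}

A subset of $G^k$ is \emph{$\Phi$-Diophantine} if it is a coordinate projection of the solution set of a finite system of $\Phi$-twisted equations. When writing a system we may require a tuple of variables and constants to lie in a set already known to be $\Phi$-Diophantine, since this only adds finitely many variables and equations.

We use the negative solution of Hilbert's tenth problem in the following form.

\begin{theorem}[Davis--Putnam--Robinson--Matiyasevich, see \cite{Matiyasevich}]\label{thm:dprm}
If $D\subseteq\Z$ is recursively enumerable, then there is a polynomial $P\in\Z[x_0,\dots,x_m]$ such that $i\in D$ if and only if $P(i,x_1,\dots,x_m)=0$ has a solution in $\Z^m$.
\end{theorem}

\subsection{Twisted conjugacy}

For $\phi\in\aut(G)$ we write $x\sim_\phi x'$ if $x\phi(U)=Ux'$ for some $U\in G$. Let
\[
\Gamma_\phi=G\rtimes_\phi\Z=\langle G,t\mid tgt^{-1}=\phi(g)\text{ for all }g\in G\rangle.
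\]
The next lemma is standard.

\begin{lemma}\label{lem:torus}
We have $x\sim_\phi x'$ if and only if $xt$ and $x't$ are conjugate in $\Gamma_\phi$. In particular, $\sim_\phi$ is an equivalence relation, and $x\sim_\phi\phi^k(x)$ for all $x\in G$ and $k\in\Z$.
\end{lemma}

\begin{proof}
For $U\in G$, the equality $x\phi(U)=Ux'$ is equivalent to $U^{-1}(xt)U=x't$. If $h^{-1}(xt)h=x't$ with $h\in\Gamma_\phi$, then multiplying $h$ on the left by a suitable power of $xt$ gives a conjugating element in $G$. Finally, $t^k(xt)t^{-k}=\phi^k(x)t$.
\end{proof}

\subsection{HNN extensions and compatible actions}\label{sec:hnn}

We write $G=\langle K,b\mid b^{-1}Cb=C'\rangle$ for the HNN extension of $K$ along a given isomorphism between subgroups $C$ and $C'$. Its Bass--Serre tree $T$ has a base vertex $o$ with stabiliser $K$. The edges $[o,bo]$ and $[b^{-1}o,o]$ have stabilisers $C$ and $C'$ respectively. We orient each edge $[go,gbo]$ from $go$ to $gbo$; this orientation is $G$-invariant.

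\p{Sign words}
The \emph{sign word} of an edge path in $T$ is the word in the alphabet $\{+,-\}$ which records whether each successive edge is crossed with or against its orientation. For $g\in G$, let $\sw(g)$ be the sign word of the geodesic $[o,go]$.

An expression $g=k_0b^{\epsilon_1}k_1\cdots b^{\epsilon_m}k_m$, with $k_l\in K$ and $\epsilon_l=\pm1$, is \emph{reduced} if it contains no $b^{-1}kb$ with $k\in C$ and no $bkb^{-1}$ with $k\in C'$. A reduced expression traces out the geodesic $[o,go]$, so $\sw(g)$ is its sequence of signs $\epsilon_1\cdots\epsilon_m$. We never cancel letters in sign words.

\p{Adapted automorphisms}
We call $\phi\in\aut(G)$ \emph{adapted} if $\phi(K)=K$ and $\phi(b)\in KbK$. In this case $go\mapsto\phi(g)o$ is a bijection of the vertices of $T$ which takes oriented edges to oriented edges. Since $T$ is a tree, it is an automorphism of $T$. Letting $t$ act by this automorphism extends the action of $G$ to an action of $\Gamma_\phi$, which preserves the orientation and in which $t$ fixes $o$. This is the compatible action of \cite[Section 2.4]{JonesLogan}; see also \cite{BassJiang}.

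\subsection{Cyclic permutations of words}

A non-empty word is \emph{primitive} if it is not of the form $u^r$ with $r\geq2$. Cyclic permutations of primitive words are primitive. A primitive word of length $m$ differs from its cyclic permutation by $r$ places whenever $0<r<m$.

Let $\mathcal U$ be the set consisting of the empty word and the three words $+$, $-$ and ${+}{-}$. The following facts are elementary, and we include proofs for convenience.

\begin{lemma}\label{lem:words}
Let $v$ and $w$ be words in $\{+,-\}$.
\begin{enumerate}
\item If $uv$ is a cyclic permutation of $uw$ for every $u\in\mathcal U$, then $v=w$.
\item At least one of the words ${+}w$ and ${-}w$ is primitive.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), let $\rho$ be the monoid homomorphism given by
\[
\rho(+)=\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad
\rho(-)=\begin{pmatrix}1&0\\1&1\end{pmatrix}.
\]
These matrices freely generate a free monoid, so $\rho$ is injective. The hypothesis gives $\tr\big(\rho(u)(\rho(v)-\rho(w))\big)=0$ for all $u\in\mathcal U$. The four matrices $\rho(u)$ span $M_2(\mathbb Q)$, and the trace form is non-degenerate. Hence $\rho(v)=\rho(w)$.

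For (2), let $m=|w|+1$ and $\zeta=\exp(2\pi\sqrt{-1}/m)$. To a word $\epsilon_0\cdots\epsilon_{m-1}$ associate the number $\sum_l\epsilon_l\zeta^l$, reading the letters as $\pm1$. If the word is a proper power of a word of length $p$, then this number is unchanged by multiplication by $\zeta^p\neq1$, so it is zero. The numbers associated to ${+}w$ and ${-}w$ differ by $2$, so they are not both zero.
\end{proof}

\section{Twisted conjugacy for adapted automorphisms}

In this section $G=\langle K,b\mid b^{-1}Cb=C'\rangle$ is an HNN extension and $\phi$ is an adapted automorphism. We prove Theorem \ref{intro:separation}, and deduce a description of the powers of $\phi$.

\subsection{Moving a conjugator along an axis}

Call $x\in G$ \emph{admissible} if $\sw(x)$ is non-empty, and begins and ends with $+$.

\begin{lemma}\label{lem:axis}
Suppose that $x$ and $x'$ are admissible and that $x\sim_\phi x'$.
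\begin{enumerate}
\item The word $\sw(x')$ is a cyclic permutation of $\sw(x)$.
\item If $\sw(x')=\sw(x)$ and this word is primitive, then there is $h\in\Gamma_\phi$ such that $x't=h^{-1}(xt)h$, $ho=o$ and $hx'o=xo$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $xt$ sends $o$ to $xo$, the segments $(xt)^k[o,xo]$, for $k\in\Z$, concatenate to form a bi-infinite path. Each of them has sign word $\sw(x)$, because $\Gamma_\phi$ preserves the orientation. At the junction of two consecutive segments the path crosses two edges positively, so it does not backtrack. Thus $xt$ is hyperbolic, this path is its axis, and its translation length is $m=|\sw(x)|$. The same description applies to $x't$.

By Lemma \ref{lem:torus}, there is $h\in\Gamma_\phi$ with $x't=h^{-1}(xt)h$. So $x't$ also has translation length $m$, and $h$ carries the axis of $x't$ to the axis of $xt$, respecting the directions of translation. After multiplying $h$ on the left by a power of $xt$, we may assume that $ho$ lies on $[o,xo]$ at a distance $r$ from $o$ with $0\leq r<m$. The segment $h[o,x'o]$ then consists of the $m$ edges of the axis of $xt$ which follow $ho$. Hence $\sw(x')$ is the cyclic permutation of $\sw(x)$ by $r$ places, which proves (1).

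Under the hypotheses of (2) we must have $r=0$. So $ho=o$, and $hx'o=h(x't)o=(xt)ho=xo$.
\end{proof}

\subsection{Separating elements}

We now multiply an unknown element by constants, chosen so that part (2) of Lemma \ref{lem:axis} applies to at least one of the products.

\begin{theorem}[Theorem \ref{intro:separation}]\label{thm:separation}
Suppose that $C$ and $C'$ have index at least $3$ in $K$, and that for some $N\geq1$ the segment $[o,b^No]$ has trivial pointwise stabiliser in $\Gamma_\phi$. Then there is a finite set $S\subseteq G\times G$ such that, for all $V,W\in G$,
\[
V=W\quad\Longleftrightarrow\quad sVs'\sim_\phi sWs'\ \text{ for all }(s,s')\in S.
\]
\end{theorem}

\begin{proof}
A group is never the union of two proper subgroups, so we may choose $f\in K\setminus(C\cup C')$. For a sign word $u=\epsilon_1\cdots\epsilon_l$, put
\[
g_u=f\,b^{\epsilon_1}f\cdots b^{\epsilon_l}f,
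\]
with $g_u=f$ if $u$ is empty. Choose a set $P\subseteq K$ of three elements $p$ whose cosets $C'p$ are distinct, and a set $Q\subseteq K$ of three elements $q$ whose cosets $qC$ are distinct. Define
\[
S=\{(b^Ng_u\,b\,p,\ q\,b)\mid u\in\mathcal U,\ p\in P,\ q\in Q\}.
\]
Only one implication needs proof, so suppose that $sVs'\sim_\phi sWs'$ for all $(s,s')\in S$.

\begin{claim}\label{claim:reduced}
There are $p\in P$ and $q\in Q$ such that substituting reduced expressions for $V$ and $W$ into $bpVqb$ and $bpWqb$ gives reduced expressions.
\end{claim}

\begin{proof}[Proof of Claim]
Let $W=k_0b^{\epsilon_1}\cdots b^{\epsilon_m}k_m$ be reduced. If $m=0$, then $bpWqb$ is reduced for all $p$ and $q$. If $m\geq1$, then it is reduced provided that $pk_0\notin C'$ and $k_mq\notin C$. So $W$ excludes at most one element of $P$ and at most one element of $Q$. The same holds for $V$, and a choice remains in each set.
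\end{proof}

Fix $p$ and $q$ as in Claim \ref{claim:reduced}. For $u\in\mathcal U$, let
\[
x_u=b^Ng_u\,b\,p\,W\,q\,b,\qquad x'_u=b^Ng_u\,b\,p\,V\,q\,b,
\]
so that $x_u\sim_\phi x'_u$. By the choice of $f$, both expressions are reduced. Therefore the geodesics $[o,x_uo]$ and $[o,x'_uo]$ both begin with $[o,b^No]$, and
\[
\sw(x_u)=(+)^N\,u\,(+)\,\sw(W)\,(+),\qquad
\sw(x'_u)=(+)^N\,u\,(+)\,\sw(V)\,(+).
\]
In particular, $x_u$ and $x'_u$ are admissible. Their sign words are cyclic permutations of $uw$ and $uv$ respectively, where
\[
w=(+)\,\sw(W)\,(+)^{N+1},\qquad v=(+)\,\sw(V)\,(+)^{N+1}.
\]
By Lemma \ref{lem:axis}(1), $uv$ is a cyclic permutation of $uw$ for every $u\in\mathcal U$. Lemma \ref{lem:words}(1) gives $v=w$, and so $\sw(x_u)=\sw(x'_u)$ for every $u\in\mathcal U$.

By Lemma \ref{lem:words}(2), we may choose $u\in\{+,-\}$ such that $\sw(x_u)$ is primitive. Let $h$ be the element given by Lemma \ref{lem:axis}(2) for $x_u$ and $x'_u$. It fixes $o$ and maps $[o,x'_uo]$ onto $[o,x_uo]$, so it fixes their common initial segment $[o,b^No]$ pointwise. By hypothesis $h=1$. Hence $x_u=x'_u$, and $V=W$.
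\end{proof}

\begin{corollary}\label{cor:powers}
Let $\phi$ and $S$ be as in Theorem \ref{thm:separation}. For all $i\in\Z$ and $W,W'\in G$,
\[
W'=\phi^i(W)\quad\Longleftrightarrow\quad sWs'\sim_\phi\phi^i(s)\,W'\,\phi^i(s')\ \text{ for all }(s,s')\in S.
\]
\end{corollary}

\begin{proof}
Put $V=\phi^{-i}(W')$. Then $\phi^i(s)W'\phi^i(s')=\phi^i(sVs')\sim_\phi sVs'$ by Lemma \ref{lem:torus}. By Theorem \ref{thm:separation}, the condition on the right is therefore equivalent to $V=W$.
\end{proof}

\section{Twisted equations in free groups and surface groups}

In this section we define integer arithmetic by twisted equations, and prove Theorems \ref{intro:makanin} and \ref{intro:re}.

\subsection{The two twists}\label{sec:setup}

Throughout the section we are in one of the following two cases. In each, $\lambda$ and $\mu$ fix all generators whose images are not specified.

\p{The free case}
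Here $G$ is free of finite rank $n\geq3$, with a basis containing $a,b,c$, and
\[
\lambda(b)=ab,\qquad\mu(b)=bc.
\]
Let $K$ be generated by the basis elements other than $b$. Then $G$ is an HNN extension of $K$ with stable letter $b$ and $C=C'=1$. To treat both cases together, we let $d$ denote the identity element in this case.

\p{The surface case}
Here $g\geq2$ and
\[
G=\langle a,b,c,d,a_3,b_3,\dots,a_g,b_g\mid[a,b]=[c,d][a_3,b_3]\cdots[a_g,b_g]\rangle,
\]
with
\[
\lambda(b)=ab,\qquad\mu(d)=cd.
\]
These are automorphisms, since $[a,ab]=[a,b]$ and $[c,cd]=[c,d]$. Let $K$ be the free group on the generators other than $b$, and put $a'=a[c,d][a_3,b_3]\cdots[a_g,b_g]$. The relation reads $b^{-1}ab=a'$, so $G$ is an HNN extension of $K$ with $C=\langle a\rangle$ and $C'=\langle a'\rangle$. The elements $a$ and $a'$ of $K$ do not commute, so $C\cap C'=1$.

\p{Common properties}
In both cases $\lambda$ and $\mu$ commute, $\lambda$ is adapted, and $C$ and $C'$ have infinite index in $K$. For each generator $x$, the exponent sum $W\mapsto|W|_x$ is a homomorphism $G\to\Z$, so no generator is a proper power. Centralisers of non-trivial elements of $G$ are cyclic, and it follows that the centralisers of $a$ and $c$ are $\langle a\rangle$ and $\langle c\rangle$.

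\subsection{Variable powers of a twist}

We first check the remaining hypothesis of Theorem \ref{thm:separation}.

\begin{lemma}\label{lem:segment}
The segment $[o,b^3o]$ has trivial pointwise stabiliser in $\Gamma_\lambda$.
\end{lemma}

\begin{proof}
It is enough to consider the translate $[b^{-1}o,b^2o]$. An element fixing it pointwise fixes $o$, so has the form $h=kt^r$ with $k\in K$ and $r\in\Z$. We have
\[
hb^{-1}o=kb^{-1}a^{-r}o=kb^{-1}o,\qquad hbo=ka^rbo.
\]
Hence $k\in C'$ and $ka^r\in C$. In the free case this gives $k=1$ and $r=0$.

In the surface case it gives $k\in C\cap C'=1$. Then
\[
b^2o=hb^2o=a^rba^rbo=b(a')^ra^rbo,
\]
so $(a')^ra^r\in C$. Thus $(a')^r\in C\cap C'$, and $r=0$.
\end{proof}

\begin{proposition}\label{prop:graph}
The set
\[
\mathcal P=\{(a^i,W,\lambda^i(W))\mid i\in\Z,\ W\in G\}
\]
is $\{\lambda\}$-Diophantine.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:segment}, Theorem \ref{thm:separation} applies to $\lambda$; let $S$ be the resulting set. Write each element $s$ occurring in a pair of $S$ as a word in the generators. Let $s[A]$ be obtained from this word by replacing $b$ with $Ab$ throughout, where $A$ is a variable. Then $s[a^i]=\lambda^i(s)$ for all $i\in\Z$.

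Consider the following finite system in the variables $A$, $W$, $W'$ and $U_{s,s'}$:
\[
[A,a]=1,\qquad sWs'\,\lambda(U_{s,s'})=U_{s,s'}\,s[A]\,W'\,s'[A]\quad\text{for }(s,s')\in S.
\]
The first equation says that $A=a^i$ for some $i$. By Corollary \ref{cor:powers}, the others can then be solved for the $U_{s,s'}$ if and only if $W'=\lambda^i(W)$.
\end{proof}

\subsection{Multiplication}

For $i\in\Z$, write $\psi_i=\mu\lambda^i$. The next lemma is the precise form of the accumulation described in the introduction.

\begin{lemma}\label{lem:product}
For $i,j,y\in\Z$, we have $bd\sim_{\psi_i}a^ybc^jd$ if and only if $y=ij$.
\end{lemma}

\begin{proof}
In both cases $\psi_i^j(bd)=a^{ij}bc^jd$, so one implication follows from Lemma \ref{lem:torus}. For the other, suppose that
\begin{equation}\label{eq:product}
bd\,\psi_i(W)=Wa^ybc^jd
\end{equation}
for some $W\in G$. Since $|\psi_i(W)|_a=|W|_a+i|W|_b$, comparing exponent sums of $a$ gives $y=i|W|_b$. It remains to show that $j=|W|_b$.

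In the free case $|\psi_i(W)|_c=|W|_c+|W|_b$, so this follows by comparing exponent sums of $c$.

In the surface case the same comparison gives $j=|W|_d$. Let $\pi$ be the homomorphism from $G$ to the free group on $b$ and $d$ which kills all other generators. Then $\pi\psi_i=\pi$, so \eqref{eq:product} shows that $\pi(W)$ commutes with $bd$. Thus $\pi(W)$ is a power of $bd$, and $|W|_d=|W|_b$.
\end{proof}

\begin{proposition}\label{prop:mult}
The set $\{(a^i,a^j,a^{ij})\mid i,j\in\Z\}$ is $\{\lambda,\mu\}$-Diophantine.
\end{proposition}

\begin{proof}
Consider the conditions
\[
(A,W,W')\in\mathcal P,\qquad[J,c]=[Y,a]=1,\qquad bd\,\mu(W')=W\,Y\,b\,J\,d.
\]
The first two say that $A=a^i$, $W'=\lambda^i(W)$, $J=c^j$ and $Y=a^y$ for some integers $i,j,y$. The last is then \eqref{eq:product}. By Proposition \ref{prop:graph} and Lemma \ref{lem:product}, projecting to $(A,J,Y)$ shows that
\[
\mathcal M=\{(a^i,c^j,a^{ij})\mid i,j\in\Z\}
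\]
is $\{\lambda,\mu\}$-Diophantine. Finally, $(A,B,Y)$ lies in the set of the statement if and only if there is $J\in G$ with $(a,J,B)\in\mathcal M$ and $(A,J,Y)\in\mathcal M$.
\end{proof}

\subsection{Single equations}

Makanin's question concerns one equation rather than a system. To pass between the two we use a device usually attributed to Mal'cev. We give the proof, since we also need it for surface groups.

\begin{lemma}\label{lem:single}
For $X,Y\in G$, we have $X^2aX^2a^{-1}=(YbYb^{-1})^2$ if and only if $X=Y=1$. Consequently, every finite system of $\Phi$-twisted equations in $G$ is equivalent to a single $\Phi$-twisted equation.
\end{lemma}

\begin{proof}
Every subgroup of $G$ generated by three elements is free. In the surface case this is because subgroups of infinite index are free, and subgroups of finite index need at least four generators. So square roots in $G$ are unique, and two non-commuting elements freely generate a free group. Moreover Lyndon's theorem \cite{Lyndon} holds in $G$: if $x^2y^2=z^2$, then $x$, $y$ and $z$ commute pairwise.

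Suppose that the equation holds. By Lyndon's theorem $X$ commutes with $aXa^{-1}$. So $X$ commutes with $a$, and $X=a^k$ for some $k$. Taking square roots gives $YbYb^{-1}=a^{2k}$, that is, $(Yb)^2=a^{2k}b^2$. By Lyndon's theorem again, $a^k$ commutes with $b$, so $k=0$. Now $(Yb)^2=b^2$, and so $Y=1$. The converse is clear.

Substituting $w_1$ and $w_2$ for $X$ and $Y$ replaces two twisted equations $w_1=1$ and $w_2=1$ by one. The last statement follows by induction.
\end{proof}

The main theorems now follow by assembling these pieces.

\begin{theorem}[Theorem \ref{intro:re}]\label{thm:re}
In both the free case and the surface case, for every recursively enumerable set $D\subseteq\Z$ there is a $\{\lambda,\mu\}$-twisted equation $w(X_0,\dots,X_m)=1$ such that
\[
D=\{i\in\Z\mid w(a^i,X_1,\dots,X_m)=1\text{ has a solution in }G\}.
\]
\end{theorem}

\begin{proof}
Take a polynomial for $D$ as in Theorem \ref{thm:dprm}. After introducing further unknowns, $D$ is the projection to the coordinate $x_0$ of the set of integer solutions of a finite system of equations of the forms $x=1$, $x+y=z$ and $xy=z$.

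Represent each integer unknown $x$ by a variable $X$ subject to $[X,a]=1$, so that $X=a^x$. Equations of the first two forms become $X=a$ and $XY=Z$. Those of the third form become finite systems of $\{\lambda,\mu\}$-twisted equations, by Proposition \ref{prop:mult}. The resulting system has a solution with $X_0=a^i$ if and only if $i\in D$. By Lemma \ref{lem:single}, it is equivalent to a single equation.
\end{proof}

\begin{corollary}[Theorem \ref{intro:makanin}]\label{cor:makanin}
In both the free case and the surface case, no algorithm decides whether a given $\{\lambda,\mu\}$-twisted equation has a solution in $G$.
\end{corollary}

\begin{proof}
Apply Theorem \ref{thm:re} to a recursively enumerable set which is not recursive.
\end{proof}

\section{Equations in automorphism groups of free groups}

In this section $n\geq4$, and we write $F_n=L*\langle z\rangle$, where $L$ is free with a basis $\mathcal B$ containing $a,b,c$. For $x\in L$, let $\ell_x$ and $r_x$ be the automorphisms of $F_n$ which fix $L$ pointwise and satisfy
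\[
\ell_x(z)=xz,\qquad r_x(z)=zx.
\]
The map $x\mapsto r_x$ is an isomorphism from $L$ to a subgroup $R\leq\aut(F_n)$. Since $L$ has trivial centraliser in $F_n$, the subgroup $R$ maps isomorphically onto its image $\bar R\leq\out(F_n)$. We show that $R$ and $\bar R$ are centralisers of finite sets, and so are defined by equations.

\p{Exposed syllables}
Each element of $F_n$ has a unique normal form $g_0z^{\epsilon_1}g_1\cdots z^{\epsilon_m}g_m$, where the \emph{syllables} $g_l$ lie in $L$, each $\epsilon_l$ is $\pm1$, and $g_l\neq1$ whenever $\epsilon_l=-\epsilon_{l+1}$. Likewise, each conjugacy class disjoint from $L$ has a cyclic normal form $z^{\epsilon_1}g_1\cdots z^{\epsilon_m}g_m$ with $m\geq1$, unique up to cyclic permutation.

The automorphism $\ell_x^k$ takes normal forms of either kind to normal forms with the same signs. It multiplies a syllable on the left by $x^{-k}$ if the syllable is preceded by $z^{-1}$, and on the right by $x^k$ if it is followed by $z$. We call a syllable \emph{exposed} if at least one of these two conditions holds.

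\begin{lemma}\label{lem:exposed}
For each exposed syllable there is $x\in\{a,b\}$ such that the syllables which replace it under $\ell_x^k$, for $k\in\Z$, are pairwise distinct. Consequently, a conjugacy class of $F_n$ is fixed by both $\ell_a$ and $\ell_b$ if and only if it meets $L$.
\end{lemma}

\begin{proof}
The first statement is clear if the syllable is multiplied on one side only. Otherwise it lies between $z^{-1}$ and $z$, so it is non-trivial, and $\ell_x^k$ conjugates it by $x^k$. A non-trivial element of $L$ cannot commute with non-trivial powers of both $a$ and $b$, so the statement holds in this case too.

Every cyclic normal form has an exposed syllable, so a conjugacy class disjoint from $L$ has an infinite orbit under $\ell_a$ or under $\ell_b$. Classes meeting $L$ are clearly fixed.
\end{proof}

\begin{lemma}\label{lem:centraliser}
The subgroup $\bar R$ is the centraliser in $\out(F_n)$ of the classes of the $\ell_x$, for $x\in\mathcal B$. The subgroup $R$ is the centraliser in $\aut(F_n)$ of the set consisting of these $\ell_x$ and the conjugations by $a$ and by $b$.
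\end{lemma}

\begin{proof}
Each $r_y$ commutes with each $\ell_x$. It also fixes $a$ and $b$, and so commutes with conjugation by these elements.

Conversely, let $\alpha\in\aut(F_n)$ commute with every $\ell_x$, $x\in\mathcal B$, up to inner automorphisms. By Lemma \ref{lem:exposed}, $\alpha$ permutes the conjugacy classes which meet $L$. Regard $F_n$ as an HNN extension of $L$ over the trivial group. Then $\alpha(L)$ is finitely generated and each of its elements fixes a vertex of the Bass--Serre tree, so $\alpha(L)$ fixes a vertex \cite[I.6.5]{Serre}. After composing $\alpha$ with an inner automorphism we have $\alpha(L)\leq L$. The same argument applies to $\alpha^{-1}$, giving $L\leq\alpha^{-1}(L)\leq gLg^{-1}$ for some $g\in F_n$. As $L$ fixes a unique vertex, $g\in L$. Hence $\alpha(L)=L$.

For $x\in\mathcal B$, the automorphisms $\alpha\ell_x$ and $\ell_x\alpha$ now agree on $L$ and differ by an inner automorphism. Since $L$ has trivial centraliser, they are equal. Evaluating at $z$ gives
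\begin{equation}\label{eq:commute}
\ell_x(\alpha(z))=\alpha(x)\,\alpha(z).
\end{equation}
Let $g_0z^{\epsilon_1}g_1\cdots z^{\epsilon_m}g_m$ be the normal form of $\alpha(z)$, where $m\geq1$ because $\alpha(z)\notin L$. By \eqref{eq:commute}, the syllables $g_1,\dots,g_m$ are unchanged by $\ell_a$ and $\ell_b$, so by Lemma \ref{lem:exposed} none of them is exposed. This forces $\epsilon_l=1$ for all $l$, and then $m=1$. So $\alpha(z)=g_0zg_1$, and \eqref{eq:commute} gives $\alpha(x)=g_0xg_0^{-1}$ for all $x\in\mathcal B$. Thus $\alpha$ is $r_{g_1g_0}$ followed by conjugation by $g_0$, which proves the first statement.

For the second statement, an element of the given centraliser is, by the first statement, some $r_y$ followed by conjugation by some $g\in F_n$. It commutes with the conjugations by $a$ and $b$, so it fixes $a$ and $b$. Hence $g$ commutes with $a$ and $b$, and $g=1$.
\end{proof}

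\begin{theorem}[Theorem \ref{intro:out}]\label{thm:out}
Let $n\geq4$. There is no algorithm which decides whether a finite system of equations with constants has a solution in $\aut(F_n)$. The same holds for $\out(F_n)$.
\end{theorem}

\begin{proof}
Extend each $\theta\in\aut(L)$ to $\hat\theta\in\aut(F_n)$ by fixing $z$. Then $\hat\theta r_x\hat\theta^{-1}=r_{\theta(x)}$ for all $x\in L$.

Take a $\{\lambda,\mu\}$-twisted equation in $L$. Replace each constant $g$ by $r_g$, and replace each symbol $\theta(X)$, where $\theta\in\{\lambda,\mu\}$, by $\hat\theta X\hat\theta^{-1}$. For each variable, add the finitely many commutation equations from Lemma \ref{lem:centraliser} which force it to lie in $R$. Since $x\mapsto r_x$ is an isomorphism from $L$ to $R$, the resulting system has a solution in $\aut(F_n)$ if and only if the original equation has a solution in $L$. Using outer classes and $\bar R$ instead gives a system in $\out(F_n)$ with the same property.

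Both constructions are effective, and $L$ has rank $n-1\geq3$. The theorem therefore follows from Corollary \ref{cor:makanin}.
\end{proof}

\end{document}
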